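\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\h}[2]{\widehat{H^{#1}_{#2}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{satz}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Nonuniqueness for perturbed mKdV-equations]{Nonuniqueness below $H^{1/4}$ for nonintegrable perturbations of the modified KdV-equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Cauchy problem
\[u_t+u_{xxx}+(u^3+au^4+bu^5)_x=0,\hspace{2cm}u(0)=u_0\]
on the line, as well as more general polynomial nonlinearities. For $(a,b)\ne(0,0)$ we construct arbitrarily small data with two different classical solutions. For every $s<\frac14$ both solutions belong to $C([0,1],H^s)$ and are limits of smooth solutions in this space. Consequently the flow has no continuous extension to $H^s$, $s<\frac14$, nor to $\h rs$, $1<r\le2$, $s<\frac12-\frac1{2r}$. Within this family, wellposedness below the threshold of Kenig, Ponce and Vega therefore holds only for the integrable equation.
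\end{abstract}

\maketitle

\section{Introduction}

For $f(u)=\pm u^3$ the Cauchy problem
\begin{equation}\label{cp}
u_t+u_{xxx}+(f(u))_x=0,\hspace{2cm}u(0)=u_0
\end{equation}
is that of the modified KdV- (mKdV-)equation. Kenig, Ponce and Vega \cite{KPV93} solved it by a contraction argument for data in $H^s(\R)$, $s\ge\frac14$. Gr\"unrock \cite{G04} extended this to the spaces with norm
\[\|u_0\|_{\h rs}=\|\langle\xi\rangle^s\widehat{u_0}\|_{L^{r'}},\hspace{1.5cm}s\ge s(r):=\tfrac12-\tfrac1{2r},\]
for $\frac43<r\le2$, and Gr\"unrock and Vega \cite{GV} reached all $r\in(1,2]$. Below $H^{1/4}$ the flow map fails to be uniformly continuous \cite{KPV01,CCT}, which rules out a contraction argument. It does not rule out wellposedness. Christ, Holmer and Tataru \cite{CHT} obtained a priori bounds for $s>-\frac18$ by methods which do not rely on integrability. Finally Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved that the mKdV-flow extends continuously to $H^s$ for every $s>-\frac12$, the full range allowed by scaling.

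Thus for mKdV itself the thresholds $\frac14$ and $s(r)$ only mark the end of a method. Now the contraction arguments are insensitive to the structure of the equation. In $H^s$, $s\ge\frac14$, they apply to each of $u^3$, $u^4$, $u^5$ (see \cite{KPV93,G04,G05}) and to linear combinations of these. The proof in \cite{HKV}, on the other hand, rests on complete integrability, and its authors remark that such nonperturbative wellposedness appears to be a feature of integrable systems. So the question remains whether integrability is really needed.

We show that it is. More precisely, let $u$ be real valued and let $f$ be a real polynomial of degree $d$ with
\begin{equation}\label{f}
f(u)=u^3+\lambda u^p+O(u^{p+1}),\quad\lambda\ne0,\quad p\ge4,\hspace{1cm}F(u):=\int_0^uf\le c(u^4+u^6).
\end{equation}
The last condition only serves to make solutions of small mass global. It holds whenever $d\le5$. We construct data $u_0$, belonging to all $\h rs$ with $1<r\le2$, $s<s(r)$, for which (\ref{cp}) has two classical solutions differing on every interval $[0,T]$. For every $s<\frac14$ both are limits of smooth solutions in $C([0,1],H^s)$; in particular they conserve the $L^2$-norm. Such data accumulate at every test function of small mass, and at every test function if $d=4$ or $F$ is bounded above. This is Theorem \ref{t2} below. For instance, if $f(u)=u^3+\lambda u^4$ with $\lambda\neq 0$, the exact threshold for wellposedness on the Sobolev scale is $\frac14$, although the cubic term alone permits $s>-\frac12$ and the quartic term alone permits $s>-\frac16$ \cite{G05}. To our knowledge neither uniqueness nor continuity of the flow had been disproved for these equations at any regularity $s\ge0$. The focusing sign of the cubic term is used in the proof; the case $f(u)=-u^3+\dots$ is left open.

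\vspace{0.3cm}

The solutions are built from two devices. Put
\[h(u)=f''(u)-6u,\hspace{1cm}Y(u)=\partial_xh(u),\hspace{1cm}Q(u)=\int f'(u)\,dx .\]
The \emph{amplifier} is a long wave packet of frequency $N$ and amplitude slightly larger than $N^{-1/2}$. It is small in $H^s$, $s<\frac14$, and modulationally unstable with rate $N^\eps$. Hence a kick $u\mapsto u+\delta Y(u)$, with $\delta$ any negative power of $N$, changes $Q(u)$ noticeably within a time $O(N^{-\eps}\log N)$. The \emph{probe} is a tiny wave of much higher frequency. It first crosses the amplifier and then a distant solution $v$, to which it gives a kick $\delta Y(v)$ with $\delta$ depending on $\frac d{dt}Q$ of the amplifier. So information is amplified and passed on. In an infinite chain of such stages, with durations tending to zero, one bit of information enters from $x=+\infty$ at $t=0$. For $f(u)=u^3$ we have $Y=0$ and $Q$ is conserved, and the mechanism disappears.

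Several ingredients have predecessors. The description of mKdV-packets by the cubic Schr\"odinger equation with small dispersion is taken from Christ, Colliander and Tao \cite{CCT}, and the instability is that of Benjamin and Feir \cite{BF}. Approximate solutions of high order are used to outlast an instability as in Grenier \cite{Gre}. In fluid mechanics, nonuniqueness was derived from instability by Jia and \v Sver\'ak (conditionally) \cite{JS} and by Vishik \cite{V}, and from a cascade through lacunary scales by Coiculescu and Palasek \cite{CP}. The nonuniqueness found by Christ \cite{Ch} for periodic Schr\"odinger equations is of another kind, since it concerns generalized solutions of negative regularity.

Section 2 contains localization estimates for approximate solutions. They are needed because nothing but mass and energy is known about an amplifier after it has been used. The two devices are constructed in section 3 and combined in section 4.

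\section{Approximate solutions}

\subsection{Conventions and conservation laws}

We write $\|\cdot\|$ for the norm of $L^2(\R)$ and
\[\E u=u_t+u_{xxx}+(f(u))_x,\hspace{1.5cm}\LL_V\phi=\phi_t+\phi_{xxx}+(V\phi)_x .\]
Functions of $(t,x)$ are defined for $t$ in a subinterval of $[0,1]$, and are continuous and piecewise $C^1$ with values in $H^\infty$. We fix a smooth even function $\chi$, nonincreasing in $|x|$, with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $(-2,2)$. The multiplier with symbol $\chi(\xi/R)$ is called $P_{\le R}$, and $P_{>R}=1-P_{\le R}$.

It is important to distinguish two kinds of constants. \emph{The exponents $C,C',C_0,C_1,\dots$ depend only on $f$.} The factors $c$, and those hidden in $O(\cdot)$, may depend on all fixed parameters, but not on the large ones $K,R,N$.

Let $E(u)=\int\frac12u_x^2-F(u)$. By (\ref{f}) and the Gagliardo-Nirenberg inequality we can fix $m_0>0$ with
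\begin{equation}\label{coer}
\|u\|_{H^1}^2\le4E(u)+c\hspace{1cm}\mbox{if }\|u\|\le m_0 .
\end{equation}
If $d=4$ or $F$ is bounded above, every $m_0$ will do. Furthermore
\begin{equation}\label{cons}
\Big|\frac d{dt}\|u\|\Big|\le\|\E u\|,\hspace{1cm}\Big|\frac d{dt}E(u)\Big|\le c(1+\|u\|_{H^1})^d\|\E u\|_{H^1}.
\end{equation}
Data in $H^\infty$ have unique local $H^\infty$-solutions, which persist as long as the $H^2$-norm is bounded \cite{Ka}. We call these \emph{smooth solutions}. For $\|u_0\|\le m_0$ they are global by (\ref{coer}), (\ref{cons}) and Lemma \ref{l1} c) below.

A difference $e=\tilde u-u$ satisfies
\begin{equation}\label{diff}
\LL_Ve=\E\tilde u-\E u,\qquad V=\int_0^1f'(u+\tau e)d\tau,\qquad\frac d{dt}\|e\|^2=-\int V_xe^2+2\int e\,\LL_Ve .
\end{equation}
In continuity arguments we control $V$ by means of
\begin{equation}\label{int}
\|e\|_{W^{1,\infty}}\le c\|e\|^{1/2}\|e\|_{H^3}^{1/2}.
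\end{equation}

\subsection{Localization in frequency and space}

We use the following linear estimates on time intervals of length at most one. If $\phi_t+\phi_{xxx}=g_1+\partial_xg_2$, then by Theorem 3.5 of \cite{KPV93}
\begin{equation}\label{kato}
\|\phi\|_{L^\infty_tL^2_x}+\|\phi_x\|_{L^\infty_xL^2_t}\le c(\|\phi(t_0)\|+\|g_1\|_{L^1_tL^2_x}+\|g_2\|_{L^1_xL^2_t}).
\end{equation}
Moreover, see \cite{KPV91,KPV93},
\begin{equation}\label{max}
\|e^{-t\partial^3}u_0\|_{L^2_xL^\infty_t}\le c\|u_0\|_{H^1},\hspace{1cm}\|e^{-t\partial^3}u_0\|_{L^8_{xt}}\le c\|u_0\| .
\end{equation}

\begin{lemma}\label{l1}
There is $C_0$ with the following property. Let $K\ge2$, $g=\E u$, $\|u\|_{L^\infty_tH^1}\le K$ and $\|g\|_{L^1_tH^1}\le1$ on an interval $I\ni t_0$. Let $R\ge K^{C_0}$ and $m\in\mathbb N$. Let $J\subset\R$ be any interval and $J^*=J+[-R^3,R^3]$. Then, with $c=c(m)$,
\begin{itemize}
\item[a)] $\|P_{>cR}u\|_{L^\infty_tL^2}\le c(\|P_{>R}u(t_0)\|+\|P_{>R}g\|_{L^1_tL^2}+R^{-m})$,
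\item[b)] $\|u\|_{L^\infty_tL^2(J)}\le c(\|u(t_0)\|_{L^2(J^*)}+\|P_{>R}u(t_0)\|+\|g\|_{L^1_tL^2}+R^{-m})$,
\item[c)] $\|u\|_{L^\infty_tH^m}\le c(K^{C_0m+1}+\|u(t_0)\|_{H^m}+\|g\|_{L^1_tH^m})$.
\end{itemize}
\end{lemma}

Proof: On a subinterval $I'$ put $Z=K+\|u_t+u_{xxx}\|_{L^1_tH^1}$. By (\ref{kato}), (\ref{max}) and Duhamel's formula, $cZ$ bounds $u$ in $L^\infty_{xt}\cap L^2_xL^\infty_t$, $u_x$ in $L^4_{xt}$, and $u_x,u_{xx}$ in $L^\infty_xL^2_t$. Hence $\|(f(u))_x\|_{L^2_tH^1}\le cZ^d$ and $Z\le K+1+c|I'|^{1/2}Z^d$. By continuity $Z\le4K$, if $|I'|$ is a small multiple of $K^{-2d}$. Summing over such intervals we get on $I$
\[\|u\|_{L^2_xL^\infty_t}+\|u_x\|_{L^\infty_xL^2_t}\le cK^C .\]
Let $\alpha(R)$ be the left hand side of (\ref{kato}) for $\phi=P_{>R}u$. We have $P_{>2dR}f(P_{\le R}u)=0$ and, since $f'(u)=O(u^2)$,
\[\|f(u)-f(P_{\le R}u)\|_{L^1_xL^2_t}\le cK^d\|u\|^2_{L^2_xL^\infty_t}\|P_{>R}u\|_{L^\infty_xL^2_t}\le cK^CR^{-1}\alpha(R).\]
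For large $C_0$ it follows from (\ref{kato}) that
\[\alpha(2dR)\le c(\|P_{>R}u(t_0)\|+\|P_{>R}g\|_{L^1_tL^2})+cR^{-1/2}\alpha(R),\hspace{1cm}\alpha(R)\le cR .\]
After $2m+2$ iterations the right hand side of a) bounds $\alpha(cR)$. This proves a), and square summation over dyadic $R$ gives c).

For b) we use the identity
\[\frac d{dt}\int\varrho u^2=\int-3\varrho'u_x^2+\varrho'''u^2+2\varrho'(uf(u)-F(u))+2\varrho ug .\]
Choose equally spaced intervals $J^*=J_0\supset\dots\supset J_{2m+2}=J$ and put $\mu_j=\|u\|_{L^\infty_tL^2(J_j)}$. Take a cutoff $\varrho$ equal to $1$ on $J_{j+1}$, with $\mathrm{supp}\,\varrho+[-1,1]\subset J_j$, $|\varrho'|+|\varrho'''|\le cR^{-3}$ and $\int|\varrho'|\le2$. The part $P_{>cR}u_x$ contributes at most $c\,\alpha(cR)^2$ to the time integral. On $\mathrm{supp}\,\varrho$ the $L^2$-norm of $P_{\le cR}u_x$ is at most $cR\mu_j+cR^{-m}$, by the decay of the kernel. So $\mu_{j+1}$ is bounded by the right hand side of b) plus $cR^{-1/2}\mu_j$. Iteration gives b). $\hfill\Box$

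\subsection{Quasi-solutions}

From now on all objects depend on a large parameter $N$. Let $K$ lie between two fixed positive powers of $N$. A function of $x$, or of $(t,x)$, has \emph{size $K$} if it vanishes for $|x|\ge K$ and all its derivatives of order $j\ge0$ are bounded by $c_jK^{j+1}$. It is \emph{negligible} if it is $O(N^{-m})$ in $H^j$ for all $m$ and $j$, uniformly in $t$. A \emph{quasi-solution} is a function $v$ on $[0,1]\times\R$ with negligible $\E v$.

\begin{kor}\label{k1}
If $\varphi$ has size $K$, $\|\varphi\|\le m_0$ and $t_0\in[0,1]$, there is a quasi-solution $v$ of size $K^{C_1}$ with $v(t_0)=\varphi$.
\end{kor}

Proof: The smooth solution $u$ with $u(t_0)=\varphi$ is bounded by $K^C$ in $H^1$. Lemma \ref{l1} c) and the equation bound its derivatives of order $j$ by $c_jK^{C(j+1)}$. For $R=K^C\ge K^2$ the function $P_{>R}\varphi$ is negligible. So $u$ is negligible on $|x|\ge2R^3$, by part b) and interpolation. Take $v=\chi(x/2R^3)u$. $\hfill\Box$

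\section{The amplifier and the probe}

\subsection{A wave packet and its linearization}

Fix $0<\eps\le\frac1{100}$ and $B\ge1$. Put
\[\omega=N^\eps,\quad A=\Big(\frac\omega{3N}\Big)^{1/2},\quad L=\frac{N^\eps}A,\quad\theta=Nx+N^3t,\quad y=\frac{x+3N^2t}L .\]
We work on $[0,T]$, where $1\le\omega T\le B\log N$. The packet is, to leading order,
\[W_0=2\,\mathrm{Re}(a^0e^{i\theta}),\hspace{1cm}a^0=A\chi(y)e^{-i\omega t\chi(y)^2},\hspace{1cm}\mbox{and we set }V_0=3W_0^2 .\]
In this subsection $a\prec\alpha$ means $|\partial_t^i\partial_x^ja|\le c_{ij}(\log N)^{c_{ij}}\alpha N^{2i}L^{-j}$ for all $i,j$.

\begin{lemma}\label{l2}
For every $m$ there is a real finite sum $W=\sum a_je^{ij\theta}$ with $\|\E W\|_{H^2}\le cN^{-m}$, with $a_1-a^0\prec AN^{-2\eps}$, and with $a_j\prec AN^{-1}$ for $|j|\ne1$. The $a_j$, $j\ne0$, vanish for $|y|\ge2$. The function $a_0(t)$ is supported within distance $2L$ of the segment joining $-3N$ and $-3N^2t$.
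\end{lemma}

Proof: Expanding $f(W)=\sum n_je^{ij\theta}$ we have $\E W=\sum E_je^{ij\theta}$ with
\begin{equation}\label{Ej}
E_j=\partial_ta_j+ijN^3a_j+(ijN+\partial_x)^3a_j+(ijN+\partial_x)n_j .
\end{equation}
Suppose that $W$ has the stated bounds and supports and that, for some $\alpha\le AN^{-2\eps}$,
\begin{equation}\label{res}
E_{\pm1}\prec\omega\alpha,\hspace{1cm}E_0\prec\alpha/N,\hspace{1cm}E_j\prec N\omega\alpha\quad(|j|\ge2).
\end{equation}
This holds for $W_0$ with $\alpha=AN^{-2\eps}$, because $(\partial_t-3N^2\partial_x)a^0+3iN|a^0|^2a^0=0$ and $3NL^{-2}=\omega N^{-2\eps}$. We add to $a_j$ the corrections
\[b_0=-\int_{1/N}^tE_0\,dt',\hspace{1cm}b_j=\frac{iE_j}{(j-j^3)N^3}\quad(|j|\ge2),\hspace{1cm}b_1=\overline{b_{-1}}=e^{-i\omega t\chi^2}g .\]
Here $\chi=\chi(y)$, $g(0)=0$ and
\[(\partial_t-3N^2\partial_x)g+2i\omega\chi^2\,\mathrm{Re}\,g=-e^{i\omega t\chi^2}E_1 .\]
The last equation is the linearization of the equation for $a^0$. It determines $\mathrm{Re}\,g$ and then $\mathrm{Im}\,g$ by integration at fixed $y$. Since $\omega T\le B\log N$, we get $b_1\prec\alpha$. Clearly $b_j\prec\alpha/N$ for $|j|\ne1$, and the supports are preserved.

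The new $E_1$ consists of dispersive terms $\prec NL^{-2}\alpha$ and of nonlinear terms $\prec NA^2\alpha(N^{-2\eps}+N^{-1}+A)$. The new $E_j$, $|j|\ge2$, are $\prec\omega\alpha$, and the new $E_0$ is $\prec(L^{-3}+A^2L^{-1})\alpha$. So (\ref{res}) holds with $\alpha N^{-2\eps}$ in place of $\alpha$. Finitely many steps complete the proof. $\hfill\Box$

\vspace{0.3cm}

For the linearization at $W_0$ the identity (\ref{diff}) only gives the growth rate $2\omega$. We need the true rate $\omega$.

\begin{lemma}\label{l3}
Let $|V|\le N$ and $\int_0^{t}\|\partial_x(V-V_0)\|_{L^\infty}dt'\le1$, where $t\le T$. Then
\[\|\phi(t)\|\le ce^{\omega t}\|\phi(0)\|+c\int_0^te^{\omega(t-t')}\|\LL_V\phi(t')\|dt' .\]
\end{lemma}

Proof: Let $G=e^{2i\theta}P_{\le1}(\chi(y)^2e^{-2i\omega t\chi(y)^2})$. The projection has a negligible effect, so $|G|\le1+N^{-1}$ and $\partial_xV_0=-4\omega\,\mathrm{Im}\,G+O(1)$. Moreover $\widehat G$ is supported in $|\xi-2N|\le2$, with $\|\widehat G\|_{L^1}\le c\log N$ and $\|(\partial_t-2iN^3)\widehat G\|_{L^1}\le N^2$.

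Let $\phi_-$ be the negative frequency part of $\phi$. As $\phi$ is real, $\|\phi_-\|^2=\frac12\|\phi\|^2$, and therefore
\[4\omega\Big|\int G\phi_-^2\Big|\le(2\omega+1)\|\phi\|^2 .\]
The remainder $\int G(\phi^2-\phi_-^2)$ is a constant multiple of
\[\iint_{\xi_1\xi_2<0}\widehat G(-\xi_1-\xi_2)\widehat\phi(\xi_1)\widehat\phi(\xi_2)\,d\xi_1d\xi_2 .\]
On the support of the integrand, $\Omega=2N^3+\xi_1^3+\xi_2^3$ satisfies $|\Omega|\ge N(\xi_1^2+\xi_2^2)\ge N^3$. Let $\mathcal B$ arise from $4\omega\,\mathrm{Im}\int G(\phi^2-\phi_-^2)$ by inserting the factor $(i\Omega)^{-1}$ in this integral. Then $|\mathcal B|\le N^{-2}\|\phi\|^2$. Using $|\xi_j/\Omega|\le N^{-2}$ for the term $(V\phi)_x$ we find
\[\frac{d\mathcal B}{dt}=4\omega\,\mathrm{Im}\int G(\phi^2-\phi_-^2)+O(\|\phi\|^2+\|\phi\|\|\LL_V\phi\|).\]
By (\ref{diff}) the quantity $\mathcal N=\|\phi\|^2-\mathcal B$ thus satisfies
\[\mathcal N'\le(2\omega+c+c\|\partial_x(V-V_0)\|_{L^\infty})\mathcal N+c\mathcal N^{1/2}\|\LL_V\phi\| ,\]
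and Gronwall's lemma applies. $\hfill\Box$

\subsection{The amplifier}

We let the packet fly from one slowly varying bump to another. The first bump converts the kick into the unstable mode, and the second one makes this mode visible in $Q$.

\begin{prop}\label{p1}
There is $C_2$ such that for large $N$ and $N^{-B}\le\delta\le N^{-C_2}$ the following holds. There are quasi-solutions $w^0,w^1$ of size $N^{C_2}$ and times $T,t_*$ with $e^{\omega T}\le\delta^{-1}$ and $N^{-\eps}\le t_*\le T-N^{-C_2}$, such that for $\sigma=0,1$
\begin{itemize}
\item[i)] $w^\sigma(0)=\psi+\sigma\delta Y(\psi)$, where $\|\psi\|_{L^1}\le N^{3\eps}$ and $\|\psi\|_{H^j}\le N^{j-\frac14+2\eps}$ for $j=0,1$,
\item[ii)] $|w^\sigma|\le1$ on $[0,T]$, and $\int_0^T\|\partial_x(f'(w^\sigma)-V_0)\|_{L^\infty}dt\le\frac12$,
\item[iii)] $q=Q(w^1)-Q(w^0)$ satisfies $N^{-C_2}\le|q(t_*)|\le-Tq'(t_*)$.
\end{itemize}
\end{prop}

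Proof: Define $T$ by $\delta e^{\omega T}=N^{-C'}$. The large exponent $C'$ is fixed below, and we take $C_2\ge2C'$, so that $e^{\omega T}\ge N^{C'}$.

\emph{Step 1: construction of $w^0$.} Put $\beta=AN^\eps$ and
\[b(x)=b_0(x)+b_0(x+3N^2T),\hspace{1cm}b_0(x)=\beta\chi(2x/L)(2+\cos Ax)^{1/(p-3)} .\]
Each derivative of $b$ costs a factor $A$. So each step of the iteration $\tilde b\mapsto b-\int_0^t(\tilde b_{xxx}+(f(\tilde b))_x)dt'$, started at $b$, gains a factor $A^3+A\beta^2\le N^{-1}$. Given $m$, we obtain $\tilde b$ with the support of $b$, with $|\partial_x^j(\tilde b-b)|\le c\beta A^j/N$ and $\|\E\tilde b\|_{H^2}\le cN^{-m}$.

Let $U=W+\tilde b$, and let $w^0$ be the quasi-solution from Corollary \ref{k1} with $w^0=U$ at time $1/N$. Put $\psi=w^0(0)$ and let $w^1$ be the quasi-solution with datum $\psi+\delta Y(\psi)$. Both have size $N^C$, with $C$ independent of $m$ and $C'$.

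We estimate $e=w^0-U$ in the norm $\tn e=\|e\|+N^{-2}\|e_{xx}\|$. As long as $\tn e\le N^{-6/5}$, we have $|e|+N^{-1}|e_x|\le cN^{-7/10}$. The usual energy estimates for $e$ and $e_{xx}$ then give
\[\Big|\frac d{dt}\tn e\Big|\le c(\kappa+1)\tn e+\tn{\E w^0-\E U},\hspace{1cm}\kappa=\sum_{j=1}^3N^{1-j}\|\partial_x^jf'(U)\|_{L^\infty}.\]
(The terms nonlinear in $e$ contribute a rate $cN\beta N^{-7/10}\le1$.) On the middle interval $[1/N,T-1/N]$ the supports of $W$ and $\tilde b$ are disjoint. There $\kappa\le c\omega$, and $\tn e\le cN^{-m}e^{c\omega T}\le N^{-2}$ if $m$ is large in terms of $B$. Note that the constant in $\kappa\le c\omega$ comes from $W_0$ and does not depend on $m$. On the two end intervals $\kappa\le cN\beta^2$ and $\tn{\E U}\le cN\beta^2AL^{1/2}$. Hence $\tn e\le c\beta^2AL^{1/2}=o(N^{-6/5})$ on all of $[0,T]$.

On $[0,1/N]$ we also have $\LL_V(xe)=3e_{xx}+Ve+x(\E w^0-\E U)$ with $V$ from (\ref{diff}). This gives $\|xe(0)\|\le cN^{-1/5}$ and thus $\|e(0)\|_{L^1}\le1$. Together with Lemma \ref{l2} this proves i). We have also shown that $e_1=w^0-W_0-b$ satisfies on $[0,T]$
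\begin{equation}\label{e1}
|e_1|+N^{-1}|\partial_xe_1|\le AN^{-\eps},\hspace{1cm}\|e_1\|+N^{-1}\|\partial_xe_1\|\le AL^{1/2}N^{-\eps}.
\end{equation}
Moreover, for $V=f'(w^0)$,
\begin{equation}\label{V}
\int_0^T\|\partial_x(V-V_0)\|_{L^\infty}+N\|V-V_0\|_{L^\infty(|y|\le2)}\,dt\le cN^{-\eps}\log N .
\end{equation}
Indeed, the integrand is $O(N\beta^2)$ on the end intervals. On the middle interval it is $O(\omega N^{-\eps})$, because there $\partial_xf'(w^0)=O(1)$ on the support of $b$.

\emph{Step 2: growth of $\Delta=w^1-w^0$.} Let $\lambda'=\lambda p(p-1)(p-2)$, so that $h'(u)=\lambda'u^{p-3}+O(u^{p-2})$. Put $\Gamma=\lambda'\beta^{p-3}NA$, $\chi_1(y)=\chi(2y)^{p-3}$ and
\[\phi_0=2\chi_1(y)\,\mathrm{Re}\big(e^{i(\theta-\omega t)}\Phi(\omega t,N^\eps y)\big),\hspace{1cm}\Phi(\tau,z)=2i+(i\cosh\tau-\sinh\tau)\cos z .\]
By (\ref{e1}) we have, in $L^2$,
\[Y(\psi)=\lambda'b^{p-3}\partial_xW_0(0)+O(|\Gamma|L^{1/2}N^{-\eps})=\Gamma\big(\phi_0(0)+O(L^{1/2}N^{-\eps})\big).\]
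The function $\Phi$ solves $\Phi_\tau+i\Phi_{zz}+i(\Phi+\overline\Phi)=0$. This makes the leading part of the first harmonic in $\LL_{V_0}\phi_0$ vanish. That of the third harmonic is removed by adding $\phi_1=\frac{3A^2}{4N^2}\chi_1\mathrm{Re}(e^{3i(\theta-\omega t)}\Phi)$. The largest remaining term has one derivative on $\chi_1$, and so
\[\|\LL_{V_0}(\phi_0+\phi_1)\|\le c\,\omega N^{-\eps}L^{1/2}e^{\omega t}.\]
Now let $V$ be the potential in (\ref{diff}) belonging to $\Delta$. Suppose $\|\Delta\|\le N^{2-C'}$ up to some time. If $C'$ is large, (\ref{int}) gives $\|\Delta\|_{W^{1,\infty}}\le N^{-3}$. So (\ref{V}) holds up to that time for this $V$ and for $f'(w^1)$. Lemma \ref{l3} yields
\begin{equation}\label{up}
\|\Delta(t)\|\le c\delta|\Gamma|L^{1/2}e^{\omega t}\le N\delta e^{\omega t}\le N^{1-C'} .
\end{equation}
By continuity this holds on $[0,T]$, and ii) follows. We apply Lemma \ref{l3} once more, to $\Delta-\delta\Gamma(\phi_0+\phi_1)$, and use (\ref{V}) to pass from $\LL_{V_0}$ to $\LL_V$. The result is
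\begin{equation}\label{Delta}
\|\Delta(T)-\delta\Gamma\phi_0(T)\|=o(\delta|\Gamma|L^{1/2}e^{\omega T}).
\end{equation}

\emph{Step 3: the function $q$.} Since $\int\psi Y(\psi)=0$, we have $\|w^1\|^2-\|w^0\|^2=O(N^2\delta^2)$. By Taylor's formula for $f'(u)-3u^2$ it follows that
\[q(T)=\int h(w^0(T))\Delta(T)+O(N^{2-2C'}).\]
By (\ref{e1}), $h(w^0)=h(b)+\lambda'b^{p-3}W_0+O(\beta^{p-3}AL^{1/2}N^{-\eps})$ in $L^2$. Up to a negligible term, $\frac d{dt}\int h(b)\Delta$ equals $\int(h(b)_{xxx}+Vh(b)_x)\Delta$. Therefore
\[\Big|\int h(b)\Delta(T)\Big|\le c\beta^{p-2}L^{1/2}\big(\|\Delta(0)\|+N^{-1}\sup_{t\le T}\|\Delta\|\big).\]
Averaging over the oscillations gives
\[\int b^{p-3}W_0(T)\phi_0(T)=-(\|\chi_1\|^2+o(1))\beta^{p-3}AL\sinh\omega T .\]
We combine this with (\ref{up}) and (\ref{Delta}). As $\Gamma^2L/N\ge N^{-p}$, we get for $C'\ge2p+6$
\[q_*:=-q(T)=(\tfrac12\|\chi_1\|^2+o(1))\,\Gamma^2LN^{-1-C'}\ge N^{-p-1-C'} .\]
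On the other hand $|q(T/2)|\le cN^{1-3C'/2}=o(q_*)$ by (\ref{up}). So there is a subinterval of $[T/2,T]$ on which $-q$ passes from $q_*/4$ to $q_*/2$ and stays between these values. It contains a point $t_*$ with $-q'(t_*)\ge q_*/2T$. Since $|q'|\le N^C$, we have $T-t_*\ge q_*N^{-C}/2$. It remains to take $C_2$ large. $\hfill\Box$

\subsection{The probe}

Let $C_3$ be a given exponent, let $N\le K$ and $10K\le X\le N^{C_3}$. With a large $D$ we put
\[M=N^D,\hspace{1cm}\ell=M^{-1/10},\hspace{1cm}t_+=t_*+2\ell,\hspace{1cm}\mu=\frac{\eta^2}{9M^4},\]
where $N^{-\eps}\le t_*\le\frac12$ and $M^{-48}\le\eta\le M^{-47}$. The number $D\ge d$ depends only on $f$. It is so large that each of the finitely many powers $N^C$ occurring below is at most $M^{1/100}$. None of these exponents $C$ depends on $D$.

\begin{prop}\label{p2}
Fix $m$. Let $v,w$ be quasi-solutions of size $K$ and $U=v+w(\cdot-X)$. For large $N$ there is a function $a$ on $[0,t_+]\times\R$ with the following properties.
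\begin{itemize}
\item[i)] $\|\E(U+a)\|\le N^{-m}$, $|\partial_x^ja|\le c_j\eta M^j$, and $a=0$ for $|x|\ge4M^2$.
\item[ii)] $\gamma_{in}:=a(0)$ is supported in $x\ge M^{3/2}$ and does not depend on $v,w,K$.
\item[iii)] $a(t_+)=\gamma_{out}+z+z_R(\cdot-X)+O(M^{-140})$ in $L^2$. Here $\gamma_{out}$ is supported in $-4M^2\le x\le-M$ and obeys the bounds in i), and $\eta^{-2}z$, $\eta^{-2}z_R$ have size $2K$.
\item[iv)] Let $\tilde z$ belong to a second pair $\tilde v,\tilde w$, possibly with another $K$, where $\|\tilde v-v\|\le\eta^{3/2}$ on $[0,t_+]$. Put $q=Q(\tilde w)-Q(w)$ and $G=\partial_xf''(v)$. Then, in $H^8$,
\[\tilde z-z=\mu\ell\big(-q'G+q\,\LL_{f'(v)}G\big)\big|_{t=t_*}+O(N^C\mu\ell^2).\]
\end{itemize}
\end{prop}

Proof: Put $\vartheta=Mx+M^3t$, $\zeta=t+x/3M^2$ and $\nu(\zeta)=\nu_0((\zeta-t_*)/\ell)$, where $\nu_0\in C_0^\infty(-1,1)$ is real with $\int\nu_0^2=1$. Let $k(x)=K$ for $|x|\le2X$ and $k(x)=M^{-2}\ell^{-1}$ otherwise. In this proof $b\prec\alpha$, also written $b=O(\alpha)$, means
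\[|\partial_t^i\partial_x^jb|\le c_{ij}\,\alpha\,\ell^{-i}k^j\hspace{1cm}\mbox{for all }i,j .\]
The meaning is the same in the coordinates $(\zeta,x)$.

\emph{Step 1: construction.} We look for a real finite sum $a=\sum a_je^{ij\vartheta}$. The $a_j$, $j\ne0$, are to be supported in $|\zeta-t_*|\le\ell$, and $a_0$ in $\{\zeta\ge t_*-\ell,\ |x|\le4M^2\}$. Write $f(U+a)-f(U)=\sum n_je^{ij\vartheta}$. Then $\E(U+a)-\E U=\sum E_je^{ij\vartheta}$, with $E_j$ given by (\ref{Ej}) with $M$ in place of $N$. We split $E_j=\Lambda_ja_j-R_j(a)$, where
\[\Lambda_0=\partial_t,\hspace{1cm}\Lambda_{\pm1}=\partial_t-3M^2\partial_x,\hspace{1cm}\Lambda_j=i(j-j^3)M^3\quad(|j|\ge2).\]
As right inverses we take $\Lambda_0^{-1}b=\int_0^tb\,dt'$ at fixed $x$, and $\Lambda_{\pm1}^{-1}b=\frac1{3M^2}\int_x^{2X}b\,dx'$ at fixed $\zeta$. They preserve the supports. For $|x|\le2X$ these supports lie in $t\ge t_*-2\ell$, and $\int_{|x|\le4M^2}k\le c/\ell$. Hence
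\[b\prec\alpha k\quad\Longrightarrow\quad\Lambda_0^{-1}b\prec K\ell\alpha,\qquad\Lambda_{\pm1}^{-1}b\prec M^{-2}\ell^{-1}\alpha .\]
Consider two sequences with entries $\prec\eta$ and difference $\prec\alpha$. Their $n_j$ differ by $O(N^C\alpha k)$, since $U=0$ and $\eta^2\le k$ for $|x|>2X$. So their $R_0$ differ by $O(N^C\alpha k)$, their $R_{\pm1}$ by $O(N^CM\alpha k)$, and the other $R_j$ by $O(N^CM^2\alpha)$. It follows that the map
\[a_j\mapsto\Lambda_j^{-1}R_j(a)+\eta\nu(\zeta)1_{|j|=1}\]
reduces differences by a factor $N^C\ell\le M^{-1/20}$. We start at $a=0$ and stop after a fixed large number of iterations. Then $a_j\prec\eta$, and the $E_j$ are smaller than any prescribed power of $N$. This proves i).

In the region $x\ge2X$ the iteration does not involve $U$, whence ii). Next, $n_j=f'(U)a_j+O(N^C\eta^2)$, and $n_j\prec\eta^3$ outside $[-K,K]\cup[X-K,X+K]$. By induction along the iteration, $a_j\prec\eta^2$ for $|j|\ne1$, and $a_j\prec\eta^3$ outside these two intervals. So iii) holds with
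\[\gamma_{out}=\sum_{j\ne0}a_je^{ij\vartheta},\qquad z=\chi(x/K)a_0,\qquad z_R=\chi(x/K)a_0(\cdot+X)\]
at time $t_+$. We also obtain
\begin{equation}\label{n01}
n_1=Va_1+O(N^C\eta^2),\qquad n_0=Va_0+f''(U)|a_1|^2+O(N^C\eta^3),\qquad V:=f'(U).
\end{equation}

\emph{Step 2: the first harmonic.} We now work in $|x|\le2X$ with the coordinates $(\zeta,x)$. In this step a prime denotes $\partial_x$ at fixed $\zeta$. By (\ref{n01}), $b=a_1/\eta$ satisfies $\mathcal Mb+\mathcal Nb\prec M^{-40}$ and $b(\zeta,2X)=\nu$, where
\begin{align*}
\mathcal Mb&=-3M^2b'+3iMb''+b'''+iMVb+(Vb)',\\
\mathcal Nb&=\partial_\zeta\Big(\frac{2i}Mb'+\frac{b''}{M^2}+\frac{Vb}{3M^2}\Big)+\partial_\zeta^2\Big(\frac{ib}{3M^3}+\frac{b'}{3M^4}\Big)+\frac{\partial_\zeta^3b}{27M^6}.
\end{align*}
For $S=\exp(-\int_x^{2X}\kappa\,dx')$ the equation $\mathcal MS=0$ reads
\[3M^2\kappa=iMV+V'+\kappa V+3iM(\kappa'+\kappa^2)+\kappa''+3\kappa\kappa'+\kappa^3 .\]
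Comparing powers of $M$ we choose $\kappa=\sum_{n=1}^6M^{-n}\kappa_n$ with $\mathcal MS\prec N^CM^{-5}$. Here $\kappa_1=iV/3$, and all $\kappa_n$ are polynomials in $V,V',\dots$ without constant term. Then
\[\mathcal N(\nu S)=-\frac1{3M^2}\partial_\zeta(\nu V)+O(N^CM^{-3}\ell^{-2}).\]
Consequently
\[b_*=\nu S+\frac1{9M^4}\partial_\zeta\Big(\nu\int_x^{2X}V\,dx'\Big)\]
satisfies $(\mathcal M+\mathcal N)b_*\prec N^CM^{-3}\ell^{-2}$, and $b_*=b$ at $x=2X$. If $b-b_*\prec\alpha$, integration of the term $-3M^2(b-b_*)'$ gives $b-b_*\prec N^C(M^{-1}\alpha+M^{-5}\ell^{-2})$. Starting from $\alpha=1$ we arrive at $b-b_*\prec M^{-9/2}$.

We need $|S|$ in the gap between $v$ and $w$. Put $\phi=e^{iMx}S$ and $\Psi=\phi''+V\phi$. Then $\Psi'=-iM^3\phi+e^{iMx}\mathcal MS$, so that
\[\big(|\Psi|^2+2M^3\,\mathrm{Im}(\overline\phi\phi')\big)'=2\,\mathrm{Re}(\overline\Psi e^{iMx}\mathcal MS)\prec N^CM^{-3}.\]
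Where $V$ vanishes locally, the bracket equals $3M^4|S|^2$. Hence $|S(\zeta,X/2)|^2=1+O(N^CM^{-7})$. For $x\le X/2$, both $S/S(\zeta,X/2)$ and $\int_x^{X/2}V$ are explicit expressions in $v$ alone. The remaining part of the integral is $\int_{X/2}^{2X}V\,dx'=Q(w(\zeta))+O(N^CM^{-2})$.

Now consider the two pairs in iv). The iterates do not depend on $K$, so we may use the larger value. By interpolation $\tilde v-v\prec\eta$. Replacing $\zeta$ by $t$ causes a relative error $N^CM^{-2}\ell^{-1}$. We conclude that
\begin{equation}\label{mod}
|\tilde a_1|^2-|a_1|^2=2\mu\,\nu(t)\,\partial_t(\nu(t)q(t))+O(\mu M^{-1/2})\hspace{1cm}\mbox{for }|x|\le X/2 .
\end{equation}

\emph{Step 3: the zeroth harmonic.} On $|x|\le X/2$ put $e=\tilde a_0-a_0+\mu\nu(t)^2q(t)G$. Note that $2\nu\partial_t(\nu q)=\partial_t(\nu^2q)+\nu^2q'$. The equations $E_0\approx0$, (\ref{n01}) and (\ref{mod}) give
\[\LL_{f'(v)}e=\mu\nu^2(-q'G+q\,\LL_{f'(v)}G)+O(N^C\mu M^{-1/2}),\]
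and $e=0$ for $t\le t_*-2\ell$. If $e\prec\alpha$, integration in $t$ shows $e\prec N^C\ell(\alpha+\mu)$. After finitely many steps $e\prec N^C\ell\mu$. We integrate once more, use $\int\nu^2=\ell$, and freeze the other factors at $t_*$. Since $\nu(t_+)=0$, this is iv). $\hfill\Box$

\section{The cascade}

We call $\varphi$ \emph{$K$-normalized} if $\varphi=\chi(x/K)P_{\le K}\varphi_*$ with $\|\varphi_*\|\le m_0$. Such a function has size $2K$, with constants $c_j$ depending only on $\chi$ and $m_0$. This will keep all constants uniform in the induction. For $\sigma\in\{0,1\}$ let $\A^\sigma(\varphi,\delta,\rho)$ be the set of all $u$ on $[0,1]\times\R$ with
\[u(0)=\varphi+\sigma\delta Y(\varphi),\hspace{1.5cm}\|\E u\|_{L^1_tH^5}\le\rho .\]
The next theorem adds one stage to the chain. It says that the kick $\delta$ on the old datum can be produced by a much smaller kick $\delta'$ on a new one.

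\begin{satz}\label{t1}
There are $D$ and $C_4$, depending only on $f$, with the following property. Let $0<\eps\le\frac1{100}$, $B\ge1$, $N\ge N_0(\eps,B)$, $M=N^D$, $\delta=M^{-100}$ and $N^{-B}\le\delta'\le M^{-200}$. Let $\varphi$ be $K_0$-normalized, where $1\le K_0\le N^{\eps/C_4}$, and let $\|\varphi\|\le m_0-N^{-1/5}$. Then there are an $M^3$-normalized $\varphi'$ and a time $t_*\le N^{-\eps/2}$ such that the following holds for $0\le s\le1$, with $\A^\sigma=\A^\sigma(\varphi',\delta',\delta'M^{-200})$.
\begin{itemize}
\item[i)] $\|\varphi'-\varphi\|_{L^1}\le2N^{3\eps}$ and $\|\varphi'-\varphi\|_{H^s}\le N^{s-\frac14+3\eps}$.
\item[ii)] $\|u^1(t_*)-u^0(t_*)\|\ge M^{-1}$ for all $u^0\in\A^0$, $u^1\in\A^1$.
\item[iii)] For every $u\in\A^\sigma$ there is $u^\flat\in\A^\sigma(\varphi,\delta,\delta N^{-\eps/2})$, vanishing for $|x|\ge M$, such that on $[0,1]$
\[\|u^\flat\|_{H^5}\le M,\qquad\|u-u^\flat\|_{H^s}\le N^{s-\frac14+3\eps},\qquad\|u-u^\flat\|_{H^4(-N,N)}\le N^{-1}.\]
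\end{itemize}
\end{satz}

Proof: \emph{Step 1: the new datum.} Let $v$ be a quasi-solution with $v(0)=\varphi$, of size $(2N^{\eps/C_4})^{C_1}$. We take $C_4$ so large that all norms of polynomials in $v$ and its derivatives which occur below are at most $N^{\eps/10}$. Proposition \ref{p1}, applied with $\delta'$, provides $\psi,w^\sigma,T,t_*,q$. Observe that $TN^{\eps/10}\le N^{-4\eps/5}$ and $t_+\le T$. We define $\eta$ by
\begin{equation}\label{eta}
-\mu\ell q'(t_*)=\delta .
\end{equation}
Since $N^{-C}\le-q'(t_*)\le N^C$, we have $M^{-48}\le\eta\le M^{-47}$.

Let $z$ be given by Proposition \ref{p2} for the pair $(v,w^0)$, with $m\ge B+200D$ and with $X$ specified in a moment. We compensate for this kick in advance. Let $v^0$ and $v^1$ be the quasi-solutions from Corollary \ref{k1} with
\[v^0(t_+)=v(t_+)-z,\hspace{1.5cm}v^1(0)=v^0(0)+\delta'Y(v^0(0)).\]
The size of $z$ does not depend on $X$. Hence $v,v^\sigma,w^\sigma$ have a common size $K=N^C$, with $C$ independent of $X$. We may therefore fix $R=N^C\ge\max(K^2,N^{C_0})$ and $X=R^4$. By (\ref{diff}), (\ref{int}) and a continuity argument, on $[0,T]$
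\begin{equation}\label{vv}
\|v^0-v\|\le N^C\eta^2,\hspace{1.5cm}\|v^1-v^0\|\le N^C\delta' .
\end{equation}
Let $U^\sigma=v^\sigma+w^\sigma(\cdot-X)$, and let $a^\sigma,\gamma^\sigma_{out},z^\sigma,z_R^\sigma$ belong to the pair $(v^\sigma,w^\sigma)$. Put
\[\varphi_*=v^0(0)+\psi(\cdot-X)+\gamma_{in},\hspace{1.5cm}\varphi'=\chi(x/M^3)P_{\le M^3}\varphi_* .\]
Then $\varphi'-\varphi_*$ is negligible. Assertion i) and the bound $\|\varphi_*\|\le m_0$ follow from Proposition \ref{p1} i).

We compare the pairs $(v^\sigma,w^\sigma)$ with $(v,w^0)$ by Proposition \ref{p2} iv). Using (\ref{eta}), (\ref{vv}) and $|q(t_*)|\le T|q'(t_*)|$ we obtain
\begin{equation}\label{kick}
v^\sigma(t_+)+z^\sigma=v(t_+)+\sigma\delta\,\partial_xf''(v(t_+))+O(\delta N^{-4\eps/5})\hspace{1cm}\mbox{in }H^8 .
\end{equation}

\emph{Step 2: the kick on the probe is not amplified.} The three parts of $\varphi_*$ have disjoint supports. So $\varphi_*+\delta'Y(\varphi_*)=(U^1+a^1)(0)+\delta'Y(\gamma_{in})$, where $\|Y(\gamma_{in})\|_{H^j}\le c\eta^2M^{j+2}$. We claim that there is $\phi$ on $[0,t_+]$ with $\phi(0)-Y(\gamma_{in})$ negligible and
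\begin{equation}\label{born}
\|\phi\|_{H^j}\le c\eta^2M^{2j+2},\hspace{1.5cm}\|\LL_{f'(U^1+a^1)}\phi\|\le M^{-135}.
\end{equation}
Let $V=f'(U^1)$. By nonstationary phase, $\phi_{lo}=e^{-t\partial^3}P_{\le M^{1/2}}Y(\gamma_{in})$ is negligible on $|x|\le2X$. So $\LL_V\phi_{lo}$ is negligible. Next let $\tilde V=P_{\le M^{1/4}}V$, which differs negligibly from $V$, and define
\[\phi_0=e^{-t\partial^3}P_{\le M^2}P_{>M^{1/2}}Y(\gamma_{in}),\qquad\phi_{n+1}=-\int_0^te^{-(t-t')\partial^3}\partial_x(\tilde V\phi_n)dt' .\]
For bounded $n$ the spectrum of $\phi_n$ lies in $\frac12M^{1/2}\le|\xi|\le3M^2$. Since $\|\tilde V\|_{L^1_xL^\infty_t}\le N^C$, each step reduces the norm in (\ref{kato}) by a factor $N^CM^{-1/2}$. Thus $\phi=\phi_{lo}+\sum_{n\le200}\phi_n$ obeys the first bound in (\ref{born}) and $\|\LL_V\phi\|\le M^{-140}$. The change from $V$ to $f'(U^1+a^1)$ adds at most $N^C\eta^3M^4$. This proves the claim.

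\emph{Step 3: the interval $[0,t_+]$.} Put $u^\sigma_*=U^\sigma+a^\sigma+\sigma\delta'\phi$, so that $\|\E u^\sigma_*\|\le c\delta'M^{-135}$. Let $u\in\A^\sigma$. By (\ref{coer}), (\ref{cons}) and Lemma \ref{l1} c) we have on $[0,1]$
\begin{equation}\label{apr}
\|u\|_{H^1}\le cN^{\frac34+2\eps},\hspace{1.5cm}\|u\|_{H^5}\le N^C .
\end{equation}
The difference $e=u-u^\sigma_*$ is negligible at $t=0$. As long as $\|e\|\le M^{-130}$, the potential $V$ in (\ref{diff}) differs from $f'(w^\sigma(\cdot-X))$ by at most $cN^{\eps/10}$ in $W^{1,\infty}$. By Proposition \ref{p1} ii), Lemma \ref{l3} applies after a translation by $X$. It gives $\|e\|\le ce^{\omega T}\delta'M^{-135}\le cM^{-135}$, and by continuity this holds on $[0,t_+]$. In particular, in $L^2$,
\begin{align}
u(t)&=v(t)+w^\sigma(t,\cdot-X)+O(M^{-46})\hspace{1cm}(t\le t_+),\label{early}\\
u(t_+)&=\gamma^\sigma_{out}+(v^\sigma(t_+)+z^\sigma)+(w^\sigma(t_+)+z_R^\sigma)(\cdot-X)+O(M^{-135}).\label{tplus}
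\end{align}
Since $N^{-C_2}\le|q(t_*)|\le c\|w^1(t_*)-w^0(t_*)\|$, assertion ii) follows from (\ref{early}).

\emph{Step 4: the interval $[t_+,1]$.} We first remove the probe. Let $\gamma=e^{-(t-t_+)\partial^3}\gamma^\sigma_{out}$. Then $\|\gamma\|_{H^j}\le cM^{j-46}$. Kato's inequality $\frac d{dt}\|e^x\gamma\|^2\le8\|e^x\gamma\|^2$, applied to $\gamma$ and its derivatives, shows that $\gamma$ is negligible on $x\ge-X$.

On $J=(-\infty,-X/2]$, Lemma \ref{l1} b) and (\ref{tplus}) give $\|u\|_{L^2(J)}\le cM^{-46}$. By interpolation with (\ref{apr}), $\|u\|_{H^1(J)}\le M^{-36}$. As $f$ vanishes to third order, $\|f(u)-f(u-\gamma)\|_{H^1(\R)}\le cM^{-117}$. Hence $u_1=u-\gamma$ satisfies $\|\E u_1\|_{L^1_tL^2}\le cM^{-117}$, and clearly $\|\E u_1\|_{L^1_tH^1}\le1$. Now Lemma \ref{l1} a), b), applied to $u_1$, and (\ref{tplus}) yield
\begin{equation}\label{gap}
\|P_{>cR}u_1\|+\|u_1\|_{L^2(x\le-X/8)}+\|u_1\|_{L^2(X/8\le x\le3X/4)}\le cM^{-117}.
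\end{equation}

Next we remove the amplifier. Put $P=P_{\le R^2}$ and $u_2=\chi(4x/X)Pu_1$. We have
\[\E(Pu_1)=P\E u_1+\partial_xP\big(f(Pu_1)-f(u_1)\big)+\partial_x(1-P)\big(f(Pu_1)-f(P_{\le R^2/2d}u_1)\big).\]
All terms have spectrum in $|\xi|\le2dR^2$. By (\ref{gap}) they are $O(N^CM^{-117})$ in $L^1_tH^5$. The additional terms caused by the spatial cutoff are supported in $X/4\le|x|\le X/2$. There $Pu_1=O(N^CM^{-117})$ in $H^8$, again by (\ref{gap}). Therefore
\begin{equation}\label{u2}
\|\E u_2\|_{L^1([t_+,1],H^5)}\le M^{-116},\hspace{1cm}\|u_2(t_+)-v^\sigma(t_+)-z^\sigma\|_{H^8}\le M^{-116}.
\end{equation}

\emph{Step 5: definition of $u^\flat$.} For $t\ge t_+$ put $u^\flat(t,x)=u_2(t,x-6\sigma\delta)$. The translation removes the first summand of $\partial_xf''(v)=6v_x+Y(v)$. So (\ref{kick}) and (\ref{u2}) give
\[u^\flat(t_+)=v(t_+)+\sigma\delta Y(v(t_+))+e_+,\hspace{1.5cm}\|e_+\|_{H^8}\le c\delta N^{-4\eps/5}.\]
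For $t\le t_+$ put $u^\flat=v+\sigma\delta Y(v)+(t/t_+)e_+$. Then $u^\flat(0)=\varphi+\sigma\delta Y(\varphi)$ and
\[\|\E u^\flat\|_{L^1([0,1],H^5)}\le\|e_+\|_{H^5}+cTN^{\eps/10}\delta+M^{-116}\le\delta N^{-\eps/2}.\]
Moreover $u^\flat$ vanishes for $|x|\ge\frac34X$ and obeys the bounds (\ref{apr}). By (\ref{early}) and (\ref{gap}), $u-u^\flat=O(M^{-46})$ in $L^2(x\le\frac34X)$ for all $t$. Interpolation with (\ref{apr}) gives the local $H^4$-bound. Finally, by (\ref{cons}),
\[\|u-u^\flat\|^2=\|u\|^2-\|u^\flat\|^2+O(M^{-46})=\|\varphi'\|^2-\|\varphi\|^2+O(M^{-46})=\|\psi\|^2+O(M^{-46}).\]
Interpolating this with the $H^1$-bound in (\ref{apr}) we complete the proof of iii). $\hfill\Box$

\vspace{0.3cm}

Let $\mathcal Z$ be the intersection of the spaces $\h rs$, $1<r\le2$, $s<s(r)$, with the topology given by all their norms. It is contained in every $H^s$, $s<\frac14$. Iterating Theorem \ref{t1} we obtain the main result.

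\begin{satz}\label{t2}
Let $f$ satisfy (\ref{f}), let $m_0$ be as in (\ref{coer}), and let $\varphi\in C_0^\infty(\R)$ with $\|\varphi\|<m_0$. Then every neighbourhood of $\varphi$ in $\mathcal Z$ contains a datum $u_0$ for which (\ref{cp}) has two solutions $u^0,u^1$ on $[0,1]$ with the following properties.
\begin{itemize}
\item[i)] They are classical: $\partial_tu^\sigma$ and $\partial_x^ju^\sigma$, $j\le3$, are continuous on $[0,1]\times\R$.
\item[ii)] Each $u^\sigma$ is the limit in $C([0,1],H^s)$, for all $s<\frac14$, of smooth solutions whose data are in $C_0^\infty$ and converge to $u_0$ in $\mathcal Z$.
\item[iii)] $u^0(t_n)\ne u^1(t_n)$ for a sequence $t_n\to0$.
\end{itemize}
\end{satz}

Proof: Let $C_5=\max(3C_4,400)$ and $N_0(\eps)=N_0(\eps,200D^2C_5/\eps)$. Choose a small $\eps_1$ and then a large $N_1\ge N_0(\eps_1)$. Given $\eps_n$ and $N_n$, put $\eps_{n+1}=\eps_n/2$ if $N_n\ge N_0(\eps_n/2)$, and $\eps_{n+1}=\eps_n$ otherwise. Set
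\[M_n=N_n^D,\hspace{1cm}N_{n+1}=M_n^{C_5/\eps_{n+1}},\hspace{1cm}\delta_n=M_{n+1}^{-100},\hspace{1cm}\rho_n=\delta_nN_{n+1}^{-\eps_{n+1}/2}.\]
Then $\eps_n\to0$, $N_n\ge N_0(\eps_n)$, $M_n^3\le N_{n+1}^{\eps_{n+1}/C_4}$ and $\rho_n\le\delta_nM_n^{-200}$.

Let $\varphi_0=\chi(x/K_0)P_{\le K_0}\varphi$ with $K_0=N_1^{\eps_1/C_4}$. Theorem \ref{t1}, with $\delta=\delta_{n-1}$ and $\delta'=\delta_n$, produces from $\varphi_{n-1}$ a function $\varphi_n$ and a time $t_n\to0$. The condition on the mass persists if $N_1$ is large. For $0\le s<s(r)=\frac1{2r'}$ H\"older's inequality gives
\[\|g\|_{\h rs}\le c\|g\|_{L^1}^{1-2/r'}\|g\|_{H^{sr'/2}}^{2/r'},\qquad\mbox{hence}\qquad\|\varphi_n-\varphi_{n-1}\|_{\h rs}\le cN_n^{s-s(r)+3\eps_n}.\]
So $\varphi_n$ converges in $\mathcal Z$ to some $u_0$. This limit lies in the given neighbourhood if $\eps_1$ is small and $N_1$ is large. Also $\delta_nY(\varphi_n)\to0$ in $\mathcal Z$, since $\varphi_n$ has size $2M_n^3$.

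Let $u_n^\sigma$ be the smooth solution with datum $\varphi_n+\sigma\delta_nY(\varphi_n)$. It belongs to $\A^\sigma(\varphi_n,\delta_n,\rho_n)$. Repeated use of Theorem \ref{t1} iii) gives, for $0\le k<n$, functions $u^\sigma_{n,k}\in\A^\sigma(\varphi_k,\delta_k,\rho_k)$. They are supported in $|x|\le M_{k+1}$ and bounded by $M_{k+1}$ in $H^5$. Uniformly in $t$ they satisfy
\begin{equation}\label{tail}
\|u_n^\sigma-u^\sigma_{n,k}\|_{H^s}\le\sum_{j>k}N_j^{s-\frac14+3\eps_j},\hspace{1cm}\|u_n^\sigma-u^\sigma_{n,k}\|_{H^4(-N_{k+1},N_{k+1})}\le1 .
\end{equation}
Thus $u_n^\sigma$ is bounded in $C([0,1],H^4_{loc})$ and, by the equation, $\partial_tu_n^\sigma$ is bounded in $C([0,1],H^1_{loc})$. By the Arzel\`a-Ascoli theorem a subsequence converges in $C([0,1],H^{15/4}_{loc})$, for both $\sigma$. The limits $u^\sigma$ are classical solutions with datum $u_0$.

For $s<\frac14$ the first bound in (\ref{tail}) shows that the set of all $u_n^\sigma(t)$ is totally bounded in $H^s$. So the convergence takes place in $C([0,1],H^s)$. Finally, Theorem \ref{t1} ii) and (\ref{tail}) with $s=0$ give for every $k\ge1$
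\[\|u^1(t_k)-u^0(t_k)\|\ge M_k^{-1}-2\sum_{j>k}N_j^{-1/5}>0 .\]
$\hfill\Box$

\vspace{0.3cm}

A continuous extension of the flow would force $u^0=u^1$. For $f(u)=u^3$, on the other hand, the flow extends continuously to $H^s$ for all $s>-\frac12$, by Theorem 1.1 of \cite{HKV}. This gives

\begin{kor}
Let $f$ satisfy (\ref{f}), and let $1<r\le2$, $s<s(r)$, $T>0$. Then the map from $C_0^\infty$-data with $\|u_0\|\le m_0$ to their solutions has no continuous extension to a neighbourhood of zero in $\h rs$, even with values in $\mathcal D'((0,T)\times\R)$. In particular, for $f(u)=u^3+au^4+bu^5$ and $-\frac12<s<\frac14$, the flow of (\ref{cp}) extends continuously to a neighbourhood of zero in $H^s$ if and only if $a=b=0$.
\end{kor}

\end{document}
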